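\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The weak sunflower conjecture]{A proof of the weak sunflower conjecture of Erd\H{o}s, Milner and Rado, with an application to a problem of Erd\H{o}s and Szemer\'edi}
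\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A weak sunflower is a collection of sets whose pairwise intersections all have the same size. We prove that every family of more than $(Cr\log r)^k$ sets of size $k$ contains a weak sunflower with $r$ members. This confirms a conjecture of Erd\H{o}s, Milner and Rado from 1974. For fixed $r$, the best previous bound was $(Cr\log k)^k$, inherited from the sunflower lemma.

We also prove that, for fixed $r$ and large $n$, a family of subsets of an $n$-element set with no such weak sunflower has size at most $\exp(n^{1-c})$, where $c>0$ is absolute. Only exponential bounds were known in this problem of Erd\H{o}s and Szemer\'edi.

Part of the proof uses the fragment method for selector processes. Small fragments give disjoint sets. Large fragments force intersection sizes to fluctuate, and we show that such fluctuations always produce a weak sunflower.
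\end{abstract}
\maketitle

\section{Introduction}

Finding regular configurations in large set systems is one of the oldest themes of extremal combinatorics. A collection of $r$ distinct sets is a \emph{sunflower} of size $r$ if all pairwise intersections are equal. It is a \emph{weak sunflower}, or weak $\Delta$-system, if all pairwise intersections have the same cardinality. Erd\H{o}s and Rado \cite{ER} conjectured that a family of $k$-element sets with no sunflower of size $r$ has at most $C_r^k$ members. Erd\H{o}s, Milner and Rado \cite{EMR} introduced weak sunflowers and proposed the corresponding statement for them; see also \cite{ES} and the survey \cite{Kos}. Let $g(k,r)$ be the largest size of a family of $k$-element sets with no weak sunflower of size $r$.

\begin{conj}[Erd\H{o}s--Milner--Rado]\label{conj:EMR}
For every $r\ge3$ there is $C_r$ such that $g(k,r)\le C_r^k$ for all $k$.
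\end{conj}

Colouring each pair of sets by the size of its intersection and applying Ramsey's theorem gives a bound of factorial type. Axenovich, Fon-Der-Flaass and Kostochka \cite{AFK} proved $g(k,3)\le C_\varepsilon(k!)^{1/2+\varepsilon}$. To our knowledge, the best bound so far for fixed $r$ is the one for ordinary sunflowers. It comes from the breakthrough of Alweiss, Lovett, Wu and Zhang \cite{ALWZ}, as refined by Rao \cite{Rao} and by Bell, Chueluecha and Warnke \cite{BCW}.

\begin{theo}[\cite{ALWZ,Rao,BCW}]\label{thm:ALWZ}
For an absolute constant $C$ and all $k,r\ge2$, every family of more than $(Cr\log k)^k$ sets of size $k$ contains a sunflower of size $r$.
\end{theo}

The argument behind Theorem \ref{thm:ALWZ} compares the sets of the family with a random set $W$ and studies the \emph{fragments} that $W$ fails to cover. It led to the proofs of the Kahn--Kalai conjecture \cite{FKNP,PPK} and of Talagrand's selector process conjecture \cite{PPT}. Pham \cite{Pham} found a common sharpening of these two results. To state it, write $X_p$ for the random subset of a finite set $X$ that contains each element independently with probability $\min\{p,1\}$. A family $\cH\subseteq2^X$ is \emph{$p$-small} if there is $\cG\subseteq 2^X$ with $\sum_{G\in\cG}p^{|G|}\le1/2$ such that every member of $\cH$ contains a member of $\cG$.

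\begin{theo}[{Pham \cite[Theorem 1.4]{Pham}}]\label{thm:selector}
Let $0<p\le 1$ and suppose that $\cH\subseteq2^X$ is not $p$-small. For each $H\in\cH$ let $\lambda_H:X\to[0,1]$ be supported on $H$, with total weight at least $1$. Then for every integer $s\ge1$, with probability at least $1-2^{-s-1}$, some $H\in\cH$ satisfies
\[
\sum_{e\in H\cap X_{C_*sp}}\lambda_H(e)\ge1-2^{-s}.
\]
Here $C_*\ge1$ is an absolute constant.
\end{theo}

The principle behind Pham's proof is that a fragment should be located inside a known set \emph{of size comparable to the fragment itself}. The cost of describing the fragment is then independent of the size of the original sets. A similar count appears in Lemma \ref{lem:large}, and we apply Theorem \ref{thm:selector} in Lemma \ref{lem:small}. In this paper we remove the dependence on $k$ from the base in Theorem \ref{thm:ALWZ} in the case of weak sunflowers.

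\subsection{The weak sunflower theorem}

Our main result proves Conjecture \ref{conj:EMR}.

\begin{theo}\label{thm:main}
There is an absolute constant $C$ such that, for all $k\ge1$ and $r\ge3$,
\[
g(k,r)\le(Cr\log r)^k.
\]
\end{theo}

The base is optimal up to a factor $O(\log r)$. Indeed, consider the edge sets of the root-to-leaf paths in the complete $(r-1)$-ary tree of depth $k$. If $r$ of them had all pairwise intersections of size $t$, they would share their first $t$ edges and then continue along $r$ different edges. Hence $g(k,r)\ge(r-1)^k$.

In the language of codes, Theorem \ref{thm:main} implies that a code of length $k$ with more than $(Cr\log r)^k$ words, over any alphabet, contains $r$ words at equal pairwise Hamming distances. Our argument controls only the sizes of intersections, and does not settle the conjecture of Erd\H{o}s and Rado.

\subsection{Families on $n$ points}

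Erd\H{o}s and Szemer\'edi \cite{ES} raised the problem of estimating the largest size $G(n,r)$ of a family of subsets of an $n$-element set with no weak sunflower of size $r$. They showed that $G(n,3)$ grows faster than any polynomial, and Kostochka and R\"odl \cite{KR} proved $G(n,r)\ge\exp(c(n\log n)^{1/3})$. In the other direction, Frankl and R\"odl \cite{FR} proved $G(n,r)\le(2-\varepsilon_r)^n$ for large $n$, and Naslund \cite{Nas} proved $G(n,3)\le(1.837+o(1))^n$.

For ordinary sunflowers the corresponding function grows exponentially, with a base smaller than $2$ by recent work of Buci\'c, He and Lee \cite{BHL}. The bounds above leave open whether $G(n,r)$ grows exponentially as well. We show that it does not.

\begin{theo}\label{thm:cube}
For all sufficiently large $n$ and all $3\le r\le n^{1/400}$,
\[
G(n,r)\le\exp\bigl(3n^{1-1/1600}\bigr).
\]
\end{theo}

\subsection{A criterion in terms of fluctuations}

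Both theorems are deduced from one criterion. We write $x,y,z$ for members of a family $\cF\subseteq2^X$ and identify them with their indicator vectors, so that $|x\cap y|=\ip xy$. For a probability measure $\nu$ on $\cF$, let $m(\nu)\in[0,1]^X$ be its mean and $\Gamma(\nu)$ its covariance matrix, and put
\[
q(\nu)=\|m(\nu)\|^2=\E_{x,y\sim\nu}|x\cap y|.
\]
Samples listed under an expectation sign are always independent. The squared Frobenius norm $\|\Gamma(\nu)\|_F^2$ is the variance of $\ip{x-m(\nu)}{y-m(\nu)}$.

Let $T(x,y,z)=|x\cap y|+|y\cap z|+|z\cap x|$. Given a weight $w:\cF^3\to[0,\infty)$ and $\lambda\ge0$, define the \emph{cost} of $\nu$ by
\[
D_\lambda(\nu)=\log\Bigl(1+\E_{x,y,z\sim\nu}\bigl[w(x,y,z)e^{-\lambda T(x,y,z)}\bigr]\Bigr).
\]

\begin{theo}\label{thm:criterion}
Let $\kappa$ exceed a sufficiently large absolute constant, let $B=\kappa^{400}$, and let $3\le r\le\kappa$. Let $\cF\subseteq2^X$, let $w:\cF^3\to[0,\infty)$, and let $\nu_0$ be a probability measure on $\cF$. Assume that
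\begin{enumerate}[label=\textup{(\roman*)}]
\item $D_0(\nu_0)\le1$;
\item $q(\nu)\le2B+2D_{1/\kappa}(\nu)$ for every probability measure $\nu$ on $\cF$;
\item $\|\Gamma(\nu)\|_F^2\ge B/\kappa$ whenever $D_{1/\kappa}(\nu)\le B/\kappa$ and $q(\nu)\ge q(\nu_0)-B/2$.
\end{enumerate}
Then $\cF$ contains a weak sunflower of size $r$.
\end{theo}

Informally, measures of small cost have intersections of size $O(B)$, and these fluctuate by nearly $\sqrt B$ or more. Neither $|X|$ nor the size of the sets appears in the statement.

\subsection{Organization}

Theorem \ref{thm:criterion} is proved in Section \ref{sec:criterion}. Section \ref{sec:fragments} contains the fragment argument and the proof of Theorem \ref{thm:main}. Theorem \ref{thm:cube} is proved in Section \ref{sec:cube}.

The exponents were chosen for convenience. Logarithms are natural unless a base is shown, and constants in $O(\cdot)$ are absolute. We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor and for the operator norm of a matrix, and $\ip AM=\operatorname{tr}(AM)$ for symmetric matrices. Measures on $\cF$ are probability measures, and inequalities between them are pointwise.

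\section{A criterion for weak sunflowers}\label{sec:criterion}

Throughout this section we assume the hypotheses of Theorem \ref{thm:criterion} and suppose, for a contradiction, that $\cF$ has no weak sunflower of size $r$. We set
\[
\delta=\kappa^{-6},\qquad H=\kappa^{110},\qquad K=\kappa^{113},
\]
and note that $\sqrt B=\kappa^{200}$.

\subsection{Strategy and main difficulty}

In the Ramsey argument, one picks a set $x$ and a popular intersection size $t$, and keeps only the sets that meet $x$ in exactly $t$ elements. Each value $t$ can be used fewer than $r$ times. With $O(B)$ possible values, one step loses $O(\log B)$ in entropy, so the whole argument loses $O(rB\log B)$. This is more than our hypotheses allow.

We therefore apply the Ramsey step only to a sparse set $\cP$ of values, a periodic union of short intervals with period slightly below $\sqrt B$. This is affordable, and it produces a measure whose intersection sizes almost never lie in $\cP$. The difficulty is to show that such a measure cannot exist. A lower bound on the variance is not enough, since the intersection sizes might all lie in an arithmetic progression with difference close to $\sqrt B$. There is also no independence between coordinates from which to derive a local limit theorem.

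We proceed in two stages. First, we choose the measure to maximize a potential, which makes it stable under conditioning and under random Gaussian tilts. The tilts are those of Eldan's stochastic localization \cite{Eldan}. We charge them by the cost $D_\lambda$ rather than by entropy, which keeps the size of the sets out of the estimates. Second, we show that stability forces the Fourier transform of the intersection size to be small at the frequencies that detect $\cP$. Here we use a familiar device from exponential sums: H\"older's inequality replaces one of the two sets by a sum of many independent copies. This sum is close enough to Gaussian for a Cauchy--Schwarz argument to apply.

\subsection{Conditioning and tilting}

The cost $D_\lambda(\nu)$ is nonnegative and nonincreasing in $\lambda$. For $h\ge0$ it satisfies
\begin{equation}\label{eq:conditioning}
\nu'\le e^h\nu\quad\Longrightarrow\quad D_\lambda(\nu')\le D_\lambda(\nu)+3h.
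\end{equation}

Fix a measure $\nu$, a centre $m\in[0,1]^X$ and a time $s>0$. For $g\in\R^X$, define
\[
L_x(g)=\exp\Bigl(\sqrt s\,\ip g{x-m}-\frac s2\|x-m\|^2\Bigr),\qquad L(g)=\E_{x\sim\nu}L_x(g),
\]
and let $\nu_g(x)=L_x(g)\nu(x)/L(g)$. Write $\E_0$ for expectation over a standard Gaussian vector $g$. Then $\E_0L=1$, and so $\E_0L^2\ge1$. For $j\in\{1,2\}$, write $\E_j$ for expectation over $g$ with density $L^j/\E_0L^j$ relative to the standard Gaussian.

\begin{lemma}\label{lem:tilt}
For $j\in\{1,2\}$ and $\lambda\ge0$,
\[
\E_jD_{\lambda+s}(\nu_g)\le D_\lambda(\nu)+3s\|m\|^2+3.
\]
\end{lemma}
\begin{proof}
Since $m$ has nonnegative entries, $\ip{x-m}{y-m}\le|x\cap y|+\|m\|^2$. Hence
\begin{align*}
\E_0[L_xL_yL_z]&=\exp\bigl(s\ip{x-m}{y-m}+s\ip{y-m}{z-m}+s\ip{z-m}{x-m}\bigr)\\
&\le\exp\bigl(sT(x,y,z)+3s\|m\|^2\bigr).
\end{align*}
Put $M(g)=\E_{x,y,z\sim\nu}[we^{-(\lambda+s)T}L_xL_yL_z]$ and $b=D_\lambda(\nu)+3s\|m\|^2\ge0$. Then $\E_0M\le e^b$, and therefore
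\[
\E_j(M/L^3)^{j/3}=\frac{\E_0M^{j/3}}{\E_0L^j}\le e^{bj/3}.
\]
We have $D_{\lambda+s}(\nu_g)=\log(1+M/L^3)\le\frac3j\log\bigl(1+(M/L^3)^{j/3}\bigr)$. By Jensen's inequality, its expectation is at most $\frac3j\log(2e^{bj/3})\le b+3$.
\end{proof}

For a symmetric matrix $A$ with $0\preceq A\preceq I/2$, define
\[
\Phi(\nu,A)=q(\nu)+\ip A{\Gamma(\nu)}-K\|A\|_F^2.
\]
If $\|\Gamma(\nu)\|\le K$, then the unique maximizing matrix is $A=\Gamma(\nu)/(2K)$, and
\begin{equation}\label{eq:optimal-A}
\max_A\Phi(\nu,A)=q(\nu)+\frac{\|\Gamma(\nu)\|_F^2}{4K}.
\end{equation}

\begin{lemma}\label{lem:bounded}
For all $\nu$, all $A$ as above and all $0\le\lambda\le1/(2\kappa)$, we have $\Phi(\nu,A)\le3B+3D_\lambda(\nu)$.
\end{lemma}
\begin{proof}
Tilt with centre $m=m(\nu)$ and time $s=1/K$. Let $x\sim\nu$ and $v=x-m$. Under $\E_1$, we may realize $g$ as $\sqrt s\,v$ plus an independent standard Gaussian vector, and then $\nu_g$ is the conditional law of $x$ given $g$. Thus $\E_1q(\nu_g)=q(\nu)+\E\|\E[v\mid g]\|^2$. Expanding $\E\|\E[v\mid g]-Ag/\sqrt s\|^2\ge0$ gives
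\[
\E\|\E[v\mid g]\|^2\ge\ip{2A-A^2}{\Gamma(\nu)}-K\|A\|_F^2\ge\ip A{\Gamma(\nu)}-K\|A\|_F^2.
\]
So $\Phi(\nu,A)\le\E_1q(\nu_g)$. Since $\lambda+s\le1/\kappa$, hypothesis (ii) and Lemma \ref{lem:tilt} bound this by
\[
2B+2\bigl(D_\lambda(\nu)+3q(\nu)/K+3\bigr).
\]
Applying (ii) once more, to $q(\nu)$, completes the proof.
\end{proof}

\subsection{The extremal measure}

Let $\theta_1=\kappa/\sqrt B$, and let $\cP$ be the set of integers $t\in[0,4B]$ such that $\theta_1t/(2\pi)$ is within $\delta$ of an integer. This set lies in $O(\kappa\sqrt B)$ intervals, each containing $O(\delta\sqrt B/\kappa)$ integers. Hence $|\cP|=O(\delta B)$.

For a nonempty $\cG\subseteq\cF$, let $\omega_t(\cG)$ be the largest number of distinct members of $\cG$ whose pairwise intersections all have size $t$. Then $\omega_t$ is monotone and $1\le\omega_t(\cG)<r\le\kappa$. Put
\[
\Omega(\nu)=\sum_{t\in\cP}\omega_t(\supp\nu).
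\]

\begin{defn}
An \emph{extremal triple} is a maximizer of
\[
\Psi(\nu,A,\lambda)=\Phi(\nu,A)-\kappa^2\bigl(D_\lambda(\nu)+\lambda B+\kappa\,\Omega(\nu)\bigr)
\]
over all measures $\nu$ on $\cF$, all $0\preceq A\preceq I/2$ and all $0\le\lambda\le1/(2\kappa)$.
\end{defn}

The domain is compact, $\Omega$ is lower semicontinuous and the other terms are continuous, so an extremal triple exists. For the rest of the section we fix one, denoted $(\nu,A,\lambda)$, and write
\[
m=m(\nu),\qquad\Gamma=\Gamma(\nu),\qquad\sigma=\|\Gamma\|_F.
\]
We also write $v=x-m$, and regard measures on $\cF$ as laws of $v$. The centre is always this fixed $m$.

We have $\Psi(\nu,A,\lambda)\ge\Psi(\nu_0,0,0)\ge q(\nu_0)-\kappa^2-\kappa^4|\cP|$. Together with Lemma \ref{lem:bounded} and (ii), this gives
\begin{equation}\label{eq:interior}
\begin{gathered}
\Phi(\nu,A)\ge q(\nu_0)-O(B/\kappa^2),\\
D_\lambda(\nu)=O(B/\kappa^2),\qquad\lambda=O(1/\kappa^2),\qquad\|m\|^2\le3B.
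\end{gathered}
\end{equation}
In particular, $\lambda+s$ lies in the permitted range for all $0\le s\le1/(4\kappa)$. For such $s$, for every $\nu'$ with $\supp\nu'\subseteq\supp\nu$, and for every $0\preceq A'\preceq I/2$, maximality yields
\begin{equation}\label{eq:upper}
\Phi(\nu',A')-\Phi(\nu,A)\le\kappa^2\bigl(D_{\lambda+s}(\nu')-D_\lambda(\nu)+sB\bigr)-\kappa^3\bigl(\Omega(\nu)-\Omega(\nu')\bigr).
\end{equation}
Here $\Omega(\nu)\ge\Omega(\nu')$, so the last term may be dropped. We will need it only in Subsection \ref{subsec:finish}.

\subsection{Key properties of the extremal measure}

We first complement \eqref{eq:upper} by a lower bound. Define
\[
\psi(v)=2\ip mv+\ip v{Av}-\ip A\Gamma.
\]

\begin{lemma}\label{lem:lower}
We have $\psi\ge-3\kappa^2$ on $\supp\nu$. Consequently, if $\supp\nu'\subseteq\supp\nu$, then
\begin{equation}\label{eq:lower}
\Phi(\nu',A)-\Phi(\nu,A)\ge\tfrac12\|m(\nu')-m\|^2-3\kappa^2.
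\end{equation}
\end{lemma}
\begin{proof}
Let $d=m(\nu')-m$. Since $\Gamma(\nu')=\E_{\nu'}vv^\top-dd^\top$, we have
\[
\Phi(\nu',A)-\Phi(\nu,A)=\E_{\nu'}\psi+\ip d{(I-A)d}\ge\E_{\nu'}\psi+\tfrac12\|d\|^2.
\]
It remains to prove the first assertion. Fix $x\in\supp\nu$ and a small $\eta>0$. Obtain $\nu'$ from $(1+\eta)\nu$ by removing mass $\eta$ at $x$. As $\E_\nu\psi=0$, we have $\E_{\nu'}\psi=-\eta\psi(x-m)$. By \eqref{eq:upper} and \eqref{eq:conditioning}, this is at most $3\kappa^2\eta$.
\end{proof}

For a measure $\nu'$ and $s\ge0$, define
\begin{equation}\label{eq:series}
\Lambda_{\nu'}(s)=\log\E_{v,v'\sim\nu'}e^{s\ip v{v'}}=\log\sum_{j\ge0}\frac{s^j}{j!}\bigl\|\E_{\nu'}v^{\otimes j}\bigr\|^2.
\end{equation}
All terms of this series are nonnegative.

\begin{lemma}[Key properties of the extremal measure]\label{lem:key}
Let $h\ge0$ and $\nu'\le e^h\nu$.
\begin{enumerate}[label=\textup{(\alph*)}]
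\item We have $\|\E_{\nu'}v\|^2\le6\kappa^2(1+h)$. For every unit vector $\xi$ and every $a>0$,
\[
\nu\{|\ip v\xi|\ge a\}\le6e^{-a^2/(6\kappa^2)}.
\]
Moreover $\|\E_{\nu'}vv^\top\|=O(\kappa^2(1+h))$, and in particular $\|\Gamma\|=O(\kappa^2)$.
\item For $0\le s\le1/(4\kappa)$, we have $\Lambda_{\nu'}(s)\le\kappa^3\bigl(s(1+h)+s^2B\bigr)$.
\item We have $B/\kappa\le\sigma^2\le\kappa^5B$.
\item If $h\le H$, then $\|\E_{\nu'}vv^\top\|_F^2\le(1+\delta)\sigma^2$.
\item We have $\nu\{\ip v{\Gamma v}<(1-\delta)\sigma^2\}\le e^{-H}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The first bound follows from \eqref{eq:lower}, \eqref{eq:upper} and \eqref{eq:conditioning}. If the event $\{\ip v\xi\ge a\}$ has measure $e^{-h'}>0$, then conditioning on it gives $a^2\le6\kappa^2(1+h')$. Applying this to $\pm\xi$ proves the tail bound. Finally,
\[
\E_{\nu'}\ip v\xi^2\le\int_0^\infty\min\bigl\{1,6e^{h-b/(6\kappa^2)}\bigr\}\,db=O(\kappa^2(1+h)).
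\]

(b) Tilt $\nu'$ with centre $m$ and time $s$. Since $\E_0[L_xL_y]=e^{s\ip{x-m}{y-m}}$,
\[
\E_2\|m(\nu'_g)-m\|^2=\frac{\E_{v,v'\sim\nu'}\bigl[\ip v{v'}e^{s\ip v{v'}}\bigr]}{\E_{v,v'\sim\nu'}e^{s\ip v{v'}}}=\frac d{ds}\Lambda_{\nu'}(s).
\]
Apply \eqref{eq:lower} and \eqref{eq:upper} to each $\nu'_g$ and average. Lemma \ref{lem:tilt}, \eqref{eq:conditioning} and $\|m\|^2\le3B$ give
\[
\frac d{ds}\Lambda_{\nu'}(s)\le2\kappa^2(6+3h+10sB).
\]
Now integrate from $0$.

(c) For $s=\kappa^{-2}/\sqrt B$, part (b) gives $\Lambda_\nu(s)\le1$. By \eqref{eq:series} we get $s^2\sigma^2/2\le e$, which proves the upper bound. By (a) we have $\|\Gamma\|\le K$, so extremality in $A$ and \eqref{eq:optimal-A} give
\begin{equation}\label{eq:A}
A=\frac\Gamma{2K},\qquad\Phi(\nu,A)=q(\nu)+\frac{\sigma^2}{4K}.
\end{equation}
By \eqref{eq:interior}, it follows that $q(\nu)\ge q(\nu_0)-B/2$ and $D_{1/\kappa}(\nu)\le B/\kappa$. The lower bound is now hypothesis (iii).

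(d) Let $d=\E_{\nu'}v$. By (a), both $\|d\|^2$ and $\|\Gamma(\nu')\|$ are $O(\kappa^2H)$, which is at most $K$. Then \eqref{eq:optimal-A}, \eqref{eq:upper} and \eqref{eq:A} give
\[
\|\Gamma(\nu')\|_F^2\le\sigma^2+4K\bigl(q(\nu)-q(\nu')+3\kappa^2H\bigr).
\]
Also $q(\nu)-q(\nu')\le2\|m\|\|d\|=O(\kappa\sqrt{BH})$. Since $\E_{\nu'}vv^\top=\Gamma(\nu')+dd^\top$,
\[
\|\E_{\nu'}vv^\top\|_F^2\le\sigma^2+O(K\kappa\sqrt{BH})+O(\kappa^4H^2)=\sigma^2+O(\kappa^{369}).
\]
This suffices, because $\delta\sigma^2\ge\kappa^{393}$.

(e) By Lemma \ref{lem:lower} and \eqref{eq:A}, on $\supp\nu$ we have
\[
\ip v{\Gamma v}\ge\sigma^2-2K\bigl(3\kappa^2+2\ip mv\bigr).
\]
By (a), $|\ip mv|=O(\kappa\sqrt{BH})$ outside a set of measure at most $e^{-H}$. The error term is then again $O(\kappa^{369})$.
\end{proof}

\subsection{Decay of the Fourier transform}

This subsection uses only the conclusions of Lemma \ref{lem:key}. Put
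\[
u_0=\kappa^{-213},\qquad u=\frac{u_0}{(1+\delta)^2}.
\]
By Lemma \ref{lem:key}(c), $u_0^2\sigma^2\ge\kappa^{-27}$. The next lemma says that long sums of samples from $\nu$ satisfy two Gaussian estimates with almost exact constants.

\begin{lemma}\label{lem:sums}
Let $S$ be an integer with $\kappa^{33}\le S\le\kappa^{48}$, and let $\gamma=Su$. Let $V=v_1+\dots+v_S$ and $V'=v'_1+\dots+v'_S$, where all summands are independent with law $\nu$. Then
\begin{gather}
\log\E e^{u\ip V{V'}}\le\bigl(\tfrac12+O(\delta)\bigr)\gamma^2\sigma^2,\label{eq:sum-laplace}\\
\P\bigl(\ip V{\Gamma V}<(1-2\delta)S\sigma^2\bigr)\le7S^2e^{-H}.\label{eq:sum-quadratic}
\end{gather}
\end{lemma}
\begin{proof}
Let $a=(\frac12+5\delta)u_0^2\sigma^2$. We first show that, for all $h\ge0$ and all $\nu',\nu''\le e^h\nu$,
\begin{equation}\label{eq:one-pair}
\log\E_{v\sim\nu',\,v'\sim\nu''}e^{u_0\ip v{v'}}\le a+\frac hH.
\end{equation}
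Expanding as in \eqref{eq:series} and using Cauchy--Schwarz, we may assume that $\nu'=\nu''$. If $h>H$, then Lemma \ref{lem:key}(b) gives $\Lambda_{\nu'}(u_0)\le2\kappa^{-210}h+\kappa^{-23}\le h/H$.

If $h\le H$, we bound the terms of the series in \eqref{eq:series}, using $\delta u_0^2\sigma^2\ge\kappa^{-33}$. The term $j=1$ is $O(\kappa^{-101})$ by Lemma \ref{lem:key}(a). The term $j=2$ is at most $(1+\delta)u_0^2\sigma^2/2$ by (d). For $s=\kappa^{-202}$, part (b) gives $\Lambda_{\nu'}(s)\le1$, so the terms with $j\ge3$ sum to at most $e(u_0/s)^3=e\kappa^{-33}$. The series is therefore at most $1+a$, which proves \eqref{eq:one-pair}.

Now let $\ell\in\R$, and suppose that the event $\cE=\{u_0\ip V{V'}\ge\ell\}$ has probability $e^{-b}>0$. Let $Q$ be the law of all $2S$ summands conditioned on $\cE$. For $1\le i,j\le S$, put
\[
Y_{ij}=(v_1,\dots,v_{i-1},v'_1,\dots,v'_{j-1}),\qquad\pi_{ij}=\P(\cE\mid Y_{ij}).
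\]
Under $Q$ and given $Y_{ij}$, the laws of $v_i$ and of $v'_j$ are both at most $\nu/\pi_{ij}$. Recall the Gibbs inequality $\E_\rho f\le\mathrm{KL}(\rho\,\|\,\rho')+\log\E_{\rho'}e^f$. We apply it with $\rho$ the conditional law of $(v_i,v'_j)$ and $\rho'$ the product of its marginals. By \eqref{eq:one-pair},
\[
u_0\E_Q\ip{v_i}{v'_j}\le I_Q(v_i;v'_j\mid Y_{ij})+a+\frac1H\E_Q\log\frac1{\pi_{ij}},
\]
where $I_Q$ denotes mutual information under $Q$. Since $\E_Q[1/\pi_{ij}]\le e^b$, the last term is at most $b/H$. By the chain rule, applied in $i$ and then in $j$,
\[
\sum_{i,j}I_Q(v_i;v'_j\mid Y_{ij})=I_Q(v_1,\dots,v_S;\,v'_1,\dots,v'_S)\le\mathrm{KL}(Q\,\|\,\nu^{\otimes2S})=b.
\]
Summing over $i$ and $j$, and using $S^2/H\le\delta$, we obtain $\ell\le S^2a+(1+\delta)b$.

Thus $u_0\ip V{V'}$ is stochastically dominated by $S^2a+(1+\delta)E$, where $E$ is a standard exponential variable. It follows that $\E e^{u\ip V{V'}}\le(2/\delta)e^{S^2a}$. This proves \eqref{eq:sum-laplace}, since $\delta\gamma^2\sigma^2\ge\kappa^{32}\ge\log(2/\delta)$.

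For \eqref{eq:sum-quadratic}, put $Q_j=\ip{v_j}{\Gamma v_j}$, so that $\|\Gamma v_j\|^2\le\|\Gamma\|Q_j=O(\kappa^2Q_j)$. We apply Lemma \ref{lem:key}(e) to each $v_j$, and the tail bound in (a) to $v_i$ with $v_j$ fixed. Outside an event of probability at most $7S^2e^{-H}$, for all $i\ne j$,
\[
Q_j\ge(1-\delta)\sigma^2,\qquad|\ip{v_i}{\Gamma v_j}|\le\kappa\sqrt{6H}\,\|\Gamma v_j\|=O\bigl(\kappa^{57}\sqrt{Q_j}\bigr).
\]
In that case $\sqrt{Q_j}\ge\kappa^{199}$, and so
\[
\ip V{\Gamma V}\ge\sum_j\Bigl(Q_j-O\bigl(\kappa^{105}\sqrt{Q_j}\bigr)\Bigr)\ge(1-\delta)\sum_jQ_j\ge(1-2\delta)S\sigma^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:fourier}
If $\kappa\le\theta\sqrt B\le\kappa^8$, then $\bigl|\E_{x,y\sim\nu}e^{i\theta|x\cap y|}\bigr|\le3e^{-\kappa/8}$.
\end{lemma}
\begin{proof}
Put $S=\lceil\kappa^5\theta^2/u_0^2\rceil$, which lies between $\kappa^{33}$ and $\kappa^{48}$. Let $\gamma,V,V'$ be as in Lemma \ref{lem:sums}, and let $\tau=\theta^2/u$. Then
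\[
\gamma\|\Gamma\|\le\delta,\qquad1/B\le\tau\le1/(4\kappa),\qquad\tau\gamma=S\theta^2.
\]
We extend $\ip\cdot\cdot$ bilinearly to $\mathbb C^X$.

\emph{Passing to sums.} Let $\chi(v')=\E_{v\sim\nu}e^{i\theta\ip v{v'+m}}$. As $\ip{v+m}{v'+m}-\ip v{v'+m}$ does not depend on $v$, it suffices to bound $\E_\nu|\chi|$. Call $v$ \emph{good} if $\ip v{\Gamma v}\ge(1-\delta)\sigma^2$. For good $v$, choose $c(v)$ of modulus $1$ with $c(v)\chi(v)^S=|\chi(v)|^S$. For all other $v$, put $c(v)=0$. Define the entire function
\[
\varphi(\zeta)=\E_{v\sim\nu}\bigl[c(v)e^{i\theta\ip\zeta v}\bigr],\qquad\zeta\in\mathbb C^X.
\]
Then $|\varphi|\le1$ on $\R^X$, and
\begin{equation}\label{eq:holder}
\E_\nu\bigl[|\chi(v)|^S\,\I(v\text{ is good})\bigr]=\E\bigl[e^{i\theta\ip Vm}\varphi(V)\bigr]\le\E|\varphi(V)|.
\end{equation}

\emph{Cauchy--Schwarz.} Let $\zeta$ be the complex Gaussian vector with density proportional to $e^{-u\|\zeta\|^2}$. We use the reproducing formula of the Bargmann--Fock space \cite{Bar}: if $f$ is entire and $\E|f(\zeta)|^2<\infty$, then $f(\xi)=\E[f(\zeta)e^{u\ip\xi{\bar\zeta}}]$ for every $\xi$. Apply it at $\xi=V$, multiply by the conjugate phase of $f(V)$, and average over $V$. Since $\E_\zeta[e^{u\ip V{\bar\zeta}}e^{u\ip{V'}\zeta}]=e^{u\ip V{V'}}$, Cauchy--Schwarz in $\zeta$ gives
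\begin{equation}\label{eq:fock}
\bigl(\E|f(V)|\bigr)^2\le\E|f(\zeta)|^2\cdot\E e^{u\ip V{V'}}.
\end{equation}
We take $f(\zeta)=\exp\bigl(\frac12\gamma u\ip\zeta{\Gamma\zeta}\bigr)\varphi(\zeta)$.

\emph{The Gaussian integral.} Write $\zeta=\alpha+i\beta$ with $\alpha,\beta\in\R^X$. Then
\[
|f(\zeta)|^2=e^{\gamma u(\ip\alpha{\Gamma\alpha}-\ip\beta{\Gamma\beta})}\,\E_{v,v'\sim\nu}\Bigl[c(v)\overline{c(v')}\,e^{i\theta\ip\alpha{v-v'}-\theta\ip\beta{v+v'}}\Bigr].
\]
Integrating over $\alpha$ and $\beta$, we find
\[
\E|f(\zeta)|^2=\det(I-\gamma^2\Gamma^2)^{-1/2}\,\E_{v,v'\sim\nu}\bigl[c(v)\overline{c(v')}\,e^{\tau J(v,v')/4}\bigr],
\]
where
\[
J(v,v')=\ip{v+v'}{(I+\gamma\Gamma)^{-1}(v+v')}-\ip{v-v'}{(I-\gamma\Gamma)^{-1}(v-v')}.
\]
Since $\gamma\|\Gamma\|\le\delta$, the determinant factor is at most $\exp\bigl((\frac12+O(\delta))\gamma^2\sigma^2\bigr)$. For the same reason, $(I+\gamma\Gamma)^{-1}\preceq I-\gamma\Gamma/2$ and $(I-\gamma\Gamma)^{-1}\succeq I+\gamma\Gamma/2$. Hence
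\[
J(v,v')\le4\ip v{v'}-\gamma\ip v{\Gamma v}-\gamma\ip{v'}{\Gamma v'}.
\]
As $c$ is supported on good vectors, we conclude that
\begin{equation}\label{eq:fock-norm}
\E|f(\zeta)|^2\le\exp\Bigl(\bigl(\tfrac12+O(\delta)\bigr)\gamma^2\sigma^2+\Lambda_\nu(\tau)-\tfrac12(1-\delta)S\theta^2\sigma^2\Bigr).
\end{equation}

\emph{Conclusion.} Let $\cE$ be the event $\ip V{\Gamma V}\ge(1-2\delta)S\sigma^2$. On $\cE$ we have
\[
|f(V)|\ge e^{(1-2\delta)\gamma^2\sigma^2/2}|\varphi(V)|.
\]
Substitute this, \eqref{eq:sum-laplace} and \eqref{eq:fock-norm} into \eqref{eq:fock}. The leading terms $\gamma^2\sigma^2$ cancel, leaving
\[
\bigl(\E[|\varphi(V)|\,\I(\cE)]\bigr)^2\le\exp\Bigl(O(\delta)\gamma^2\sigma^2+\Lambda_\nu(\tau)-\tfrac13S\theta^2\sigma^2\Bigr).
\]
By the choice of $S$, the quantity $Su^2$ is within a constant factor of $\kappa^5\theta^2$. Using Lemma \ref{lem:key}(b) and (c), we get
\[
\delta\gamma^2\sigma^2=O(S\theta^2\sigma^2/\kappa),\qquad\Lambda_\nu(\tau)\le\frac{2\kappa^3\theta^4B}{u^2}=O(S\theta^2\sigma^2/\kappa).
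\]
Since $\theta^2\sigma^2\ge\kappa$, it follows that $\E[|\varphi(V)|\,\I(\cE)]\le e^{-S\kappa/8}$. By \eqref{eq:sum-quadratic},
\[
\E|\varphi(V)|\le e^{-S\kappa/8}+7S^2e^{-H}\le2e^{-S\kappa/8}.
\]
Finally, \eqref{eq:holder}, H\"older's inequality and Lemma \ref{lem:key}(e) give $\E_\nu|\chi|\le2e^{-\kappa/8}+e^{-H}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}\label{subsec:finish}

We use the Erd\H{o}s--Tur\'an inequality \cite{ET}: for a finitely supported random variable $\xi$ in $\R/\Z$, an arc $J$ and an integer $N\ge1$,
\[
\bigl|\P(\xi\in J)-|J|\bigr|=O\Bigl(\frac1N+\sum_{j=1}^N\frac{|\E e^{2\pi ij\xi}|}j\Bigr).
\]
Let $x,y\sim\nu$ be independent, and take $\xi=\theta_1|x\cap y|/(2\pi)$ and $N=\lfloor\kappa^7\rfloor$. Lemma \ref{lem:fourier} applies to each frequency $j\theta_1$ with $1\le j\le N$. Hence $\xi$ is within $\delta$ of an integer with probability $2\delta-O(\kappa^{-7})$.

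The variable $|x\cap y|$ has mean $\|m\|^2\le3B$ and variance $\sigma^2+2\ip m{\Gamma m}=O(\kappa^5B)$. By Chebyshev's inequality, it exceeds $4B$ with probability $O(\kappa^5/B)$. Thus $\P(|x\cap y|\in\cP)\ge\delta$. Since $|\cP|=O(\delta B)$, there are $t\in\cP$ and $x_0\in\supp\nu$ with
\[
\nu\{y:|x_0\cap y|=t\}\ge2B^{-2}.
\]

Suppose first that $\nu(x_0)\ge B^{-2}$, and let $\nu'$ be the point mass at $x_0$. By \eqref{eq:conditioning} and \eqref{eq:interior}, $D_{1/\kappa}(\nu')\le B/\kappa$. By \eqref{eq:lower} and \eqref{eq:interior}, $q(\nu')\ge\Phi(\nu',A)\ge q(\nu_0)-B/2$. Since $\Gamma(\nu')=0$, this contradicts (iii).

Therefore the family $\{y\ne x_0:|x_0\cap y|=t\}$ has measure at least $B^{-2}$. Let $\nu'$ be $\nu$ conditioned on this family. Any members of $\supp\nu'$ with pairwise intersections of size $t$ can be extended by $x_0$, so $\Omega(\nu')\le\Omega(\nu)-1$. Now \eqref{eq:lower}, \eqref{eq:upper} and \eqref{eq:conditioning} give
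\[
-3\kappa^2\le\Phi(\nu',A)-\Phi(\nu,A)\le6\kappa^2\log B-\kappa^3.
\]
This is false for large $\kappa$, which proves Theorem \ref{thm:criterion}.\qed

\section{Finding weak sunflowers from fragments}\label{sec:fragments}

We now prove Theorem \ref{thm:main}. We add a member of the family to a random set and consider the resulting fragment. If the fragment is usually bounded in terms of $r$, then Theorem \ref{thm:selector} gives $r$ disjoint sets. Otherwise we obtain a measure with large intersections. We show that these intersections cannot come from a common core, which provides the fluctuations required by Theorem \ref{thm:criterion}.

Fix $r\ge3$ and set
\[
p=\frac1{4r},\qquad\kappa_0=C_1r,\qquad B_0=\kappa_0^{400},\qquad s=\lceil\log_2(20B_0)\rceil,\qquad R=\frac{e^9C_*s}p.
\]
Here $C_1\ge600$ is an absolute constant, so large that Theorem \ref{thm:criterion} applies to all $\kappa\ge\kappa_0$ and that $\kappa_0\ge2\log^2(R/p)$ for all $r\ge3$. Then $R=O(r\log r)$. We show that every family of more than $R^k$ sets of size $k$ contains a weak sunflower of size $r$.

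\subsection{Reduction to spread families}

We begin with the usual passage to a link, as in \cite{ALWZ} and \cite[Section 4]{Pham}. Let $d(J)$ be the number of sets in the family that contain $J$, and choose $J$ maximizing $d(J)R^{|J|}$. The maximum exceeds $R^k$, so $d(J)\ge2$ and $|J|<k$. Let $\cF$ consist of the sets $x\setminus J$, where $x$ ranges over the members containing $J$. These sets are nonempty, and it suffices to find a weak sunflower among them. By the choice of $J$, the uniform measure $\mu$ on $\cF$ satisfies
\begin{equation}\label{eq:spread}
\mu\{x:G\subseteq x\}\le R^{-|G|}\qquad\text{for all }G\subseteq X.
\end{equation}

\subsection{Small and large fragments}

Let $W\sim X_p$ and $x\sim\mu$ be independent, and put $Z=W\cup x$. We use the Bayesian form of the switching from $W$ to $Z$, as in the work of Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}. Define the increasing function
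\[
N(Y)=\sum_{y\in\cF:\,y\subseteq Y}\mu(y)p^{-|y|},\qquad Y\subseteq X.
\]
Then $\P(Z=Y)=N(Y)\P(X_p=Y)$, and the conditional law of $x$ given $Z$ is
\[
\mu_Z(y)=\frac{\mu(y)p^{-|y|}\,\I(y\subseteq Z)}{N(Z)}.
\]
Given $(W,x)$, let $y$ and $z$ be independent samples from $\mu_Z$. Conditionally on $Z$, the sets $x,y,z$ are then independent with law $\mu_Z$. The \emph{fragment} $y\setminus W$ is contained in $x\cap y$.

\begin{lemma}\label{lem:small}
If $\P(q(\mu_Z)\le B_0)\ge9/10$, then $\cF$ contains $r$ pairwise disjoint sets.
\end{lemma}
\begin{proof}
Since $\E[|x\cap y|\mid Z]=q(\mu_Z)$, Markov's inequality gives $\P(|x\cap y|\le10B_0)\ge4/5$. Let
\[
\cH_W=\{y\setminus W:y\in\cF,\ |y\setminus W|\le10B_0\},
\]
and let $a(W)$ be the $\mu$-measure of the sets that contain a member of $\cH_W$. Then $\E a(W)\ge4/5$, so $a(W)\ge1/2$ with probability at least $3/5$.

Fix such a $W$. If $\emptyset\in\cH_W$, then $W$ already contains a member of $\cF$. Otherwise, suppose that every member of $\cH_W$ contains a member of $\cG$. By \eqref{eq:spread}, $\sum_{G\in\cG}R^{-|G|}\ge1/2$. Whether or not $\emptyset\in\cG$, this implies $\sum_{G\in\cG}(2/R)^{|G|}\ge1$. Hence $\cH_W$ is not $(2/R)$-small.

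Apply Theorem \ref{thm:selector} to $\cH_W$ with uniform weights; this case is essentially the theorem of Park and Pham \cite{PPK}. We have $10B_0\,2^{-s}<1$ and $2C_*s/R\le p$. So an independent sample $W'\sim X_p$ contains a member of $\cH_W$ with probability at least $9/10$, and then $W\cup W'$ contains a member of $\cF$.

It follows that $X_{2p}$ contains a member of $\cF$ with probability greater than $1/2$. As in \cite{BCW}, assign each element of $X$ independently and uniformly to one of $2r$ parts. Each part has the law of $X_{2p}$, so the expected number of parts containing a member of $\cF$ exceeds $r$.
\end{proof}

In the remaining case we must show that $x\cap y\cap z$ is noticeably smaller than $x\cap y$. This step resembles the principle of \cite{Pham} described in the introduction. We locate $x\cap y\cap z$ inside $x\cap y$, at a cost of $2^{|x\cap y|}$. Locating it inside $x$ would introduce a dependence on $k$. Define
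\[
w_0(x,y,z)=R^{|x\cap y\cap z|}\,p^{|z\cap(x\cup y)|}\,2^{-|x\cap y|}.
\]

\begin{lemma}[Switching for three sets]\label{lem:large}
If $\P(q(\mu_Z)>B_0)>1/10$, then there is a measure $\nu$ on $\cF$ with $q(\nu)>B_0$ and $\E_{x,y,z\sim\nu}w_0\le1600$.
\end{lemma}
\begin{proof}
Summing over the possible values of $Z$, we see that the pair $(x,y)$ has law
\[
\rho(x,y)=\mu(x)\mu(y)p^{-|x\cap y|}\,\E_W\frac1{N(W\cup x\cup y)}.
\]
In the same way, the probability that the triple equals $(x,y,z)$ and $N(Z)\ge1/40$ is
\[
\mu(x)\mu(y)\mu(z)\,p^{-|x\cap y|-|z\cap(x\cup y)|}\,\E_W\frac{\I\bigl(N(W\cup x\cup y\cup z)\ge1/40\bigr)}{N(W\cup x\cup y\cup z)^2}.
\]
Since $N$ is increasing, this is at most $40\rho(x,y)\mu(z)p^{-|z\cap(x\cup y)|}$. For fixed $x$ and $y$, \eqref{eq:spread} gives
\[
\E_{z\sim\mu}R^{|x\cap y\cap z|}\le\sum_{G\subseteq x\cap y}R^{|G|}\mu\{z:G\subseteq z\}\le2^{|x\cap y|}.
\]
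Therefore $\E[w_0(x,y,z)\,\I(N(Z)\ge1/40)]\le40$.

By Markov's inequality, the probability that $N(Z)\ge1/40$ and $\E_{x,y,z\sim\mu_Z}w_0>1600$ is at most $1/40$. Also $\P(N(Z)<1/40)\le1/40$, because $N$ is the density of the law of $Z$ relative to that of $X_p$. Some value of $Z$ with $q(\mu_Z)>B_0$ avoids both events, and we take $\nu=\mu_Z$.
\end{proof}

A bound on the expectation of $w_0$ forces fluctuations, even after substantial losses.

\begin{lemma}\label{lem:variance}
Let $0\le\lambda\le1$, and suppose that $\E_{x,y,z\sim\nu}[w_0e^{-\lambda T}]\le e^{4q(\nu)}$. Then
\[
\|\Gamma(\nu)\|_F^2\ge\frac{2q(\nu)}{\kappa_0}.
\]
\end{lemma}
\begin{proof}
Write $m=m(\nu)$, $q=\sum_em_e^2>0$ and $q_3=\sum_em_e^3$. For independent samples from $\nu$,
\[
\E|x\cap y\cap z|=q_3,\qquad\E|z\cap(x\cup y)|=2q-q_3,\qquad\E T=3q.
\]
By Jensen's inequality,
\[
q_3\log R-(2q-q_3)\log(1/p)-q\log2-3q\le4q.
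\]
Hence $q_3\log(R/p)\le q\,(2\log(1/p)+8)$. As $Rp\ge e^9$, this gives $q-q_3\ge q/\log(R/p)$. Keeping only the diagonal of $\Gamma(\nu)$ and using Cauchy--Schwarz, we obtain
\[
\|\Gamma(\nu)\|_F^2\ge\sum_em_e^2(1-m_e)^2\ge\frac{(q-q_3)^2}q\ge\frac q{\log^2(R/p)}\ge\frac{2q}{\kappa_0}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Pairwise disjoint sets form a weak sunflower. By Lemma \ref{lem:small}, we may therefore assume that the hypothesis of Lemma \ref{lem:large} holds. It remains to choose the scale at which to apply Theorem \ref{thm:criterion}. For integers $j\ge0$, let
\[
B_j=2^jB_0,\qquad\kappa_j=B_j^{1/400},\qquad\lambda_j=\sum_{0\le i<j}\frac1{\kappa_i}.
\]
The series is geometric, and $\lambda_j\le600/\kappa_0\le1$ for all $j$. Call $j$ \emph{attainable} if some measure $\nu$ on $\cF$ satisfies
\[
q(\nu)\ge B_j\qquad\text{and}\qquad\E_{x,y,z\sim\nu}\bigl[w_0e^{-\lambda_jT}\bigr]\le e^{B_j}.
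\]
By Lemma \ref{lem:large}, $0$ is attainable. Since $q(\nu)\le k$ for every $\nu$, there is a largest attainable $j$. Let $\nu_0$ be a measure that attains it, and put
\[
B=B_j,\qquad\kappa=\kappa_j,\qquad w=w_0e^{-\lambda_jT-B}.
\]
We check the hypotheses of Theorem \ref{thm:criterion}. Clearly $r\le\kappa$, and (i) holds because $D_0(\nu_0)\le\log2$.

Let $\nu$ be any measure on $\cF$, and write $D=D_{1/\kappa}(\nu)$. By the definition of the cost,
\begin{equation}\label{eq:next-scale}
\E_{x,y,z\sim\nu}\bigl[w_0e^{-\lambda_{j+1}T}\bigr]\le e^{B+D}.
\end{equation}
Let $i>j$ be the least index with $B_i\ge B+D$, so that $B_i\le2B+2D$. Since $\lambda_i\ge\lambda_{j+1}$ and $i$ is not attainable, \eqref{eq:next-scale} forces $q(\nu)<B_i$. This proves (ii).

Finally, suppose that $D\le B/\kappa$ and $q(\nu)\ge q(\nu_0)-B/2$. Then $q(\nu)\ge B/2$ and $B+D\le4q(\nu)$. By \eqref{eq:next-scale} and Lemma \ref{lem:variance}, $\|\Gamma(\nu)\|_F^2\ge B/\kappa_0\ge B/\kappa$. This proves (iii).

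Theorem \ref{thm:criterion} now gives a weak sunflower of size $r$. Hence $g(k,r)\le R^k$.\qed

\section{Weak sunflowers on $n$ points}\label{sec:cube}

When the ground set has $n$ elements, we can take $B=n$, and the fluctuations come directly from entropy.

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Let $|X|=n$, $B=n$ and $\kappa=n^{1/400}$. Suppose that $\cF\subseteq2^X$ satisfies $\log|\cF|\ge3n\kappa^{-1/4}$. Let $\nu_0$ be uniform on $\cF$, and put
\[
w(x,y,z)=|\cF|^2\,\I(x=y=z).
\]
Then $D_0(\nu_0)=\log2$, and $q(\nu)\le n$ for every $\nu$. So (i) and (ii) of Theorem \ref{thm:criterion} hold.

For (iii), suppose that $D_{1/\kappa}(\nu)\le n/\kappa$. Since $T\le3n$, we have $|\cF|^2\sum_x\nu(x)^3\le e^{4n/\kappa}$. By Jensen's inequality, the Shannon entropy of $\nu$ is at least
\[
-\frac12\log\sum_x\nu(x)^3\ge\log|\cF|-\frac{2n}\kappa\ge2n\kappa^{-1/4}.
\]
A Bernoulli variable with mean $a$ has entropy at most $2\log(\sqrt a+\sqrt{1-a})\le2\sqrt{a(1-a)}$. Writing $m=m(\nu)$, subadditivity of entropy and H\"older's inequality give
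\[
n\kappa^{-1/4}\le\sum_{e\in X}\sqrt{m_e(1-m_e)}\le n^{3/4}\Bigl(\sum_{e\in X}m_e^2(1-m_e)^2\Bigr)^{1/4}.
\]
Thus $\|\Gamma(\nu)\|_F^2\ge\sum_em_e^2(1-m_e)^2\ge n/\kappa$, which is (iii). By Theorem \ref{thm:criterion}, $\cF$ contains a weak sunflower of size $r$ for every $3\le r\le\kappa$.
\end{proof}

\end{document}
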